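# The c = 1 barrier for conformally covariant loop measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no Malliavin–Kontsevich–Suhov loop measure exists with central charge $c>1$, even if finiteness is required only in one thin annulus. With the known results for $c\le 1$, this shows that the SLE loop measures are the only ones. We also determine all parameters for which the Virasoro algebra has an Airault–Malliavin unitarizing measure on bounded univalent functions. Finally, we show that an exponential moment of the Loewner energy of the equipotentials of an SLE loop equals the Virasoro character.

## 1. Introduction

### 1.1 Loop measures

Let $\Lambda^*$ be the normalized Brownian loop measure [FL]. Let $\mu$ be a nonzero Borel measure on Jordan curves in $\hat{\mathbb C}$, and let $c\in\mathbb R$. For a domain $D$ conformally equivalent to the unit disc $\mathbb D$, put
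$$d\mu_D(\gamma)=\mathbf 1_{\gamma\subset D}\,e^{\frac c2\Lambda^*(\gamma,D^c)}\,d\mu(\gamma).$$
We call $\mu$ a *Malliavin–Kontsevich–Suhov (MKS) measure of central charge $c$* if:

- $\Phi_*\mu_D=\mu_{\Phi(D)}$ for every such $D$ and every conformal map $\Phi$ on $D$;
- $\mu(O(A))<\infty$ for some round annulus $A$ containing the unit circle, where $O(A)$ is the set of non-contractible loops in $A$.

The second condition follows from local finiteness. It is also what is needed for the Onsager–Machlup ratio of Carfagnini and Wang [CW] to make sense. Their theorem identifies the formal density of such a measure as $\exp(\frac c{24}I^L)$, where $I^L$ is the Loewner energy.

**Known results.** Kontsevich and Suhov [KS] conjectured existence and uniqueness for $c\le1$.

- Existence was proved by Zhan [Z], after [We, BD, KW]. The measure is the $\mathrm{SLE}_\kappa$ loop measure, with $\kappa\in(0,4]$ and $c(\kappa)=(6-\kappa)(3\kappa-8)/(2\kappa)$.
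- Uniqueness was proved by Werner [We] for $c=0$ and by Baverez and Jego [BJ1] for all $c\le 1$. Cai and Gao [CG] gave another proof for $0<c\le1$.
- Maibach and Peltola [MP] showed that, under smoothness and symmetry assumptions, multiples of the Brownian loop term give the only restriction rules up to equivalence.

The remaining case is $c>1$, where loop measures were conjectured not to exist [KS, Be]. Schramm's argument does not apply, because no Markov property is assumed. We prove the conjecture.

**Theorem 1.** *There is no MKS measure of central charge $c>1$.*

The proof uses only the interior domain of the loop, and only maps $\Phi$ that fix $\infty$. So it also covers measures on bounded simply connected domains containing $0$ whose boundaries need not be simple. After an inversion, it covers the weak restriction measures of [BJ1].

### 1.2 Unitarizing measures

Let $\mathcal S$ be the compact class of univalent maps $f(z)=z+\sum_{k\ge1}a_kz^{k+1}$ on $\mathbb D$, and let $\mathcal S_b$ be the set of bounded ones. For $f\in\mathcal S_b$, the *electrical thickness* is
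$$\theta(f)=\log\operatorname{cap}\overline{f(\mathbb D)}\ \ge 0 .$$

Let $\mathcal P=\mathbb C[a_k,\bar a_k:k\ge1]$. A bar over a power series conjugates its coefficients. Write $Sf$ for the Schwarzian derivative, and set
$$q(w)=\frac{f'(w)^2}{f(w)^2}-\frac1{w^2}=\sum_{n\ge1}q_nw^{n-2},\qquad u(z)=\frac z{w(z-w)}=\sum_{n\ge1}w^{n-2}z^{1-n}.$$
Define derivations $J$ and $\mathcal L(w)=\sum_{n\ge1}\mathcal L_nw^{n-2}$ of $\mathcal P$ by $Ja_k=ka_k$, $J\bar a_k=-k\bar a_k$, and
$$\mathcal L(w)f(z)=\frac{f'(w)^2}{f(w)^2}\frac{f(z)^2}{f(z)-f(w)}-\frac{f(z)}{w^2}-u(z)f'(z),\qquad \mathcal L_n\bar f(z)=z^{n+1}\bar f'(z).\tag{1}$$
For parameters $c_L$ and $\Delta$, put
$$\sum_{n\ge1}W_n^\Delta w^{n-2}=\mathcal L(w)-\frac{c_L}{12}Sf(w)-\Delta\, q(w).$$

Kirillov's representation of the Virasoro algebra with central charge $c_L$ and weight $\Delta$ acts on $\mathbb C[a_1,a_2,\dots]$ as follows [KY]. For $n\geq1$, $L_n$ is the derivation with $L_nf=z^{n+1}f'$. Also $L_0=\Delta+J$ and $L_{-n}=-W^\Delta_n$.

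Following Airault and Malliavin [AM], a probability measure $\pi$ is *$(c_L,\Delta)$-unitarizing* if $L_n$ and $L_{-n}$ are formally adjoint in $L^2(\pi)$ for all $n\ge0$. Equivalently,
$$\int JG\,d\pi=\int W_n^\Delta G\,d\pi=0\qquad(G\in\mathcal P,\ n\ge1).\tag{2}$$

Let $\pi_\kappa$ be the shape measure of the $\mathrm{SLE}_\kappa$ loop. This is the law of the normalized interior Riemann map of a loop surrounding $0$.

**Theorem 2.** *Let $c_L,\Delta\in\mathbb R$. A $(c_L,\Delta)$-unitarizing measure on $\mathcal S_b$ exists if and only if*
$$c_L\ge25\quad\text{and}\quad\Delta>\frac12+\frac\kappa{16},$$
*where $\kappa\in(0,4]$ is defined by $c_L=26-c(\kappa)$. It is then unique, and equals $\pi_{\kappa,\Delta}\propto e^{2(1-\Delta)\theta}\pi_\kappa$.*

The link between SLE and unitarizing measures with $c_L=26-c\ge 25$ is due to Baverez and Jego [BJ2]; see also [Ba, §1.2]. The new content of Theorem 2 is that there are no others. For $1<c_L<25$ and $\Delta>0$ the Verma module is unitary, so there is no algebraic obstruction in that range. We do not treat measures carried by unbounded functions.

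### 1.3 Loewner energy at fixed κ

Put $f_r(z)=f(rz)/r$, and write $I^L(f_r)$ for the Loewner energy of $f_r(\partial\mathbb D)$.

**Theorem 3.** *For $\kappa\in(0,4]$, $\Delta>\frac12+\frac\kappa{16}$ and $0<r<1$,*
$$\int\exp\Big(\frac{26-c(\kappa)}{24}\,I^L(f_r)+2\Delta\,\theta(f_r)\Big)\,d\pi_{\kappa,\Delta}(f)=\prod_{n\ge1}\frac1{1-r^{2n}} .$$

### 1.4 Method

Write $26-c=1+6Q^2$, so that $c>1$ means $Q^2<4$. The proof of Theorem 1 has four steps.

1. Restriction covariance implies a cut-off form of (2) (§3). Infinitesimal restriction was developed in [CP, BJ1, GQW], and the shift $c\mapsto26-c$ was found for SLE in [BJ2]. We need it for every $c$ and derive it directly.
2. A Feigin–Fuchs free-field computation turns (2) into a Gaussian identity (§4). It is an analogue of Sheffield's coupling [Sh], and it holds for every $Q$.
3. For $0<Q<2$ this identity forces a subcritical multiplicative chaos to vanish, which is impossible (§5). For $Q^2\le0$ a second moment suffices.
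4. A Phragmén–Lindelöf argument controls the cut-off (§6).

## 2. Preliminaries

For $f\in\mathcal S$, define the following functions, with the branches that vanish at the origin:
$$\ell(z)=\log\frac{f(z)}z=\sum_{k\ge1}\ell_kz^k,\qquad\lambda(z)=\log\frac{zf'(z)}{f(z)},$$
$$B(z,w)=\log\frac{1/f(z)-1/f(w)}{1/z-1/w}=\sum_{j,k\ge1}b_{jk}z^jw^k .$$
Then $\lambda(z)=B(z,z)+\ell(z)$.

Let $K(z,w)=-\log|1-z\bar w|$. The Grunsky matrix $\mathbf B=(\sqrt{jk}\,b_{jk})$ has norm at most $1$. Hence for real $\alpha_i$,
$$\Big|\sum\alpha_i\alpha_jB(z_i,z_j)\Big|\le\sum\alpha_i\alpha_jK(z_i,z_j).\tag{3}$$

Let $f\in\mathcal S_b$. Let $g$ map $\mathbb D^*=\{|z|>1\}$ conformally onto the unbounded component of the complement of $\overline{f(\mathbb D)}$, with $\log(g(z)/z)=\theta+\sum_{k\ge1}\ell_k^*z^{-k}$. The sets $f(\{\delta<|z|<1\})$ and $g(\{1<|z|<1/\delta\})$ are disjoint. Compare their areas in the metric $|d\zeta|/|\zeta|$ with the area between $f(\delta\partial\mathbb D)$ and $g(\delta^{-1}\partial\mathbb D)$. Letting $\delta\to0$ gives
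$$\sum k|\ell_k|^2+\sum k|\ell_k^*|^2\le2\theta,\tag{4}$$
with equality if the boundary is an analytic Jordan curve. By Cauchy–Schwarz,
$$|\ell(z)|^2\le2\theta\,K(z,z).\tag{5}$$
The same bound holds on the exterior side. So the boundary of $f(\mathbb D)$ is uniformly close to the unit circle when $\theta$ is small.

We use the following results from the literature.

**(A) Goluzin's variation formula** [Go, Ch. III, §3]. Let $F:\mathbb D\to\Omega$ be the Riemann map of a bounded domain, with $F(0)=0$ and $F'(0)>0$. Let $v$ be holomorphic on $\mathbb C\setminus\{0\}$, and write $v(F(z))/(zF'(z))=\sum_{k\in\mathbb Z}e_kz^k$. If $\partial\Omega$ moves along the flow of $v$, the derivative of the normalized Riemann map is
$$zF'(z)\Big(\operatorname{Re}e_0+\sum_{k\ge1}(e_k+\overline{e_{-k}})z^k\Big).$$

**(B) Loewner energy.** Let $\gamma$ be an analytic Jordan curve surrounding $0$, with interior map $F$. Put $f=F/F'(0)$ and let $g$ be as above. By [W1, TT],
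$$I^L(\gamma)=\frac1\pi\int_{\mathbb D}\Big|\frac{f''}{f'}\Big|^2+\frac1\pi\int_{\mathbb D^*}\Big|\frac{g''}{g'}\Big|^2-4\theta=-12\log\det(1-\mathbf B\mathbf B^*).\tag{6}$$
Let $\Phi_s$ be the flow of a vector field $v$ that is a polynomial in $1/\zeta$. The first variation formula of [TT, SW], written in contour form, is
$$\frac d{ds}\Big|_{s=0}I^L(\Phi_s\gamma)=-4\operatorname{Re}\operatorname{Res}_0\big(v\cdot S(F^{-1})\big).\tag{7}$$
If $\Phi$ is conformal on an annular neighbourhood $A$ of $\gamma$, then by [W2, Thm. 4.1] and [CW, Thm. 1.2],
$$I^L(\Phi\gamma)-I^L(\gamma)=12\big(\Lambda^*(\gamma,A^c)-\Lambda^*(\Phi\gamma,\Phi(A)^c)\big).\tag{8}$$
This also holds with a simply connected $D\supset A$ in place of $A$, if $\Phi$ is conformal on $D$. Indeed, $\Lambda^*(\gamma,A^c)-\Lambda^*(\gamma,D^c)$ is a mass of Brownian loops in $D$, so it is conformally invariant.

**(C) SLE loops** [Z], [ACSW, §1.3 and Thm. 1.3]. For $\kappa\le4$, the $\mathrm{SLE}_\kappa$ loop measure is an MKS measure of central charge $c(\kappa)$. On loops surrounding $0$, it is the product of a Haar measure on scales and the probability measure $\pi_\kappa$. Moreover, $\int e^{t\theta}d\pi_\kappa<\infty$ if and only if $t<1-\kappa/8$.

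**Definition.** Let $0<\theta_0\le\infty$. A finite measure $\nu$ on $\{f\in\mathcal S_b:\theta<\theta_0\}$ is a *$(c_L,\Delta)$-Ward measure below $\theta_0$* if it is rotation invariant and
$$\int\psi(\theta)\,W_n^\Delta G\,d\nu=-\frac12\int\psi'(\theta)\,q_nG\,d\nu\tag{9}$$
for all $G\in\mathcal P$, $n\ge1$ and $\psi\in C_c^1([0,\theta_0))$.

Replacing $\psi$ by $\psi e^{-2(\Delta'-\Delta)\theta}$ gives, for every $\Delta'\in\mathbb C$,
$$\int\psi\, e^{-2(\Delta'-\Delta)\theta}\,W_n^{\Delta'}G\,d\nu=-\frac12\int\psi'\,e^{-2(\Delta'-\Delta)\theta}\,q_nG\,d\nu.\tag{10}$$

## 3. From restriction to Ward identities

Let $\mu$ be an MKS measure of central charge $c\in\mathbb R$. It is Möbius invariant, because $\Lambda^*$ is. In particular it charges the loops that separate $0$ from $\infty$.

For such a loop, let $F=\rho f$ be the interior Riemann map, with $\rho>0$ and $f\in\mathcal S_b$. Let $R=\rho e^\theta$ be the capacity of the loop. Put
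$$E=\{\gamma:\ 1\le R<e^{\theta_0},\ \theta<\theta_0\},$$
and let $\nu$ be the image of $\mu|_E$ under $\gamma\mapsto f$.

**Proposition 4.** *Suppose that all loops of $E$ lie in a fixed compact subset of a round annulus $A$ centred at $0$, with $\mu(O(A))<\infty$. Then $\nu$ is a $(26-c,1)$-Ward measure below $\theta_0$, and $\nu(\theta<t)>0$ for every $t>0$.*

By the remark after (5), the hypothesis holds for small $\theta_0$. For SLE it holds for every finite $\theta_0$, by (C) and Koebe's theorem.

*Proof.* **Positivity.** Let $t<\theta_0$. Every loop surrounding $0$ surrounds a closed polygon $\Pi$ with rational vertices, with $0$ in its interior and $\operatorname{cap}\Pi>e^{-t}R$. There are countably many polygons, so one of them works for a set of loops of positive measure.

Map the exterior of this polygon onto $\mathbb D^*$, fixing $\infty$. The image loops satisfy $1\le\rho\le R<e^t$. By covariance they form a set of positive measure.

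**Step 1: infinitesimal restriction.** Fix $m\ge1$ and $t\in\mathbb C$. Let $\Phi_s$ be the flow of $tv_m$, where $v_m(\zeta)=\zeta^{1-m}$. Shrinking $A$ if necessary, choose $D=\{|\zeta|>\delta\}\cup\{\infty\}$ containing $\bar A$. For small $s$, the map $\Phi_s$ is conformal on $D$ and preserves $R$.

Put $\sigma_m(\gamma)=\operatorname{Res}_0(v_m\,S(F^{-1}))$. We claim that for $\gamma\in O(A)$,
$$C_s(\gamma):=\Lambda^*(\gamma,D^c)-\Lambda^*(\Phi_s\gamma,\Phi_s(D)^c)=-\frac13\int_0^s\operatorname{Re}\big(t\sigma_m(\Phi_{s'}\gamma)\big)\,ds'.\tag{11}$$
For the analytic curves $\gamma_r=F(r\partial\mathbb D)$ with $r$ near $1$, this follows from (7) and (8).

The difference $\Lambda^*(\gamma_r,D^c)-\Lambda^*(\gamma,D^c)$ is the finite mass of the Brownian loops inside $\gamma$ that meet both $D^c$ and $\gamma_r$. It decreases to $0$ as $r\uparrow1$. The same holds for the image curves. On the right of (11), the integrands converge boundedly, by Carathéodory's kernel theorem. This proves (11).

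Let $H=\mathbf 1_{1\le R<e^{\theta_0}}\,\psi(\theta)\,G$ with $G\in\mathcal P[\rho^{\pm1}]$. For small $s$, covariance gives
$$\int H\,d\mu=\int_{O(A)}H(\Phi_s\gamma)\,e^{\frac c2C_s(\gamma)}\,d\mu(\gamma).$$
By (A), the derivative along the flow has the form $t\partial_m+\bar t\,\bar\partial_m$. With the coefficients $e_k$ of $v_m$,
$$\partial_mF=zF'\Big(\frac{e_0}2+\sum_{k\ge1}e_kz^k\Big),\qquad\partial_m\bar F=z\bar F'\Big(\frac{e_0}2+\sum_{k\ge1}e_{-k}z^k\Big),\qquad\partial_m\theta=-\frac{e_0}2 .$$
Each Taylor coefficient here lies in $\mathcal P[\rho^{\pm1}]$, so it stays bounded along the flow. We may therefore differentiate under the integral. The part linear in $t$ is
$$\int\Big(\partial_mH-\frac c{12}\sigma_mH\Big)d\mu=0.\tag{12}$$

**Step 2: change of frame.** Let $p_m(w)=F'(w)^2F(w)^{m-2}$ and $T(w)=\sum_{m\ge1}p_m(w)\partial_m$. Each power of $w$ involves finitely many $m$. Summing a geometric series,
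$$\sum_mp_m(w)\frac{v_m(F(z))}{F'(z)}=u(z)+U_1(w,z)+U_2(w,z),$$
where
$$U_1=\frac{F'(w)^2}{F'(z)(F(z)-F(w))}-\frac1{z-w},\qquad U_2=\frac{F'(w)^2}{F(w)F'(z)}-\frac1w .$$
The sum $U_1+U_2$ is holomorphic in $z$ and equals $-q(w)z+O(z^2)$. Hence $\sum_m p_me_0=-q$, and $\sum_m p_me_{-k}=w^{k-2}$ for $k\geq 1$. It follows that
$$T(w)F(z)=F'(z)U(w,z),\qquad U=U_1+U_2+\tfrac12q(w)z,\qquad T(w)\theta=\tfrac12q(w).$$
Substituting $f=F/\rho$ and $\bar f=\bar F/\rho$, and comparing with (1), we find that on $\mathcal P$
$$T(w)=\mathcal L(w)+\tfrac12q(w)J .$$
Also $\sum_mp_m\sigma_m=F'(w)^2\,S(F^{-1})(F(w))=-Sf(w)$.

**Step 3: the divergence.** We have
$$\sum_mF(w)^{m-2}\partial_mF(z)=\frac{F'(z)}{F'(w)^2}\,U(w,z).$$
Apply $F'(w)(2\partial_z+\partial_w)$ and set $z=w$. On the diagonal this operator kills $F'(z)/F'(w)^2$, so
$$\sum_m\partial_mp_m(w)=(2\partial_z+\partial_w)U\big|_{z=w}.$$
With $N=F''/F'$, Taylor expansion gives
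$$U_1=-\tfrac32N(w)+\big(\tfrac{13}{12}N(w)^2-\tfrac23N'(w)\big)(z-w)+O((z-w)^2).$$
So $U_1$ contributes $-\frac{13}6Sf$. The term $U_2$ contributes $-q$, and $\frac12qz$ contributes $q+\frac12wq'$. Therefore
$$\sum_m\partial_mp_m=-\tfrac{13}6Sf+\tfrac12wq' .$$

Now take $G\in\mathcal P$, apply (12) to $p_mH$, and sum over $m$. Rotation invariance and $Jq=wq'+2q$ give
$$\int\tfrac12q\,JH\,d\mu=-\int(\tfrac12wq'+q)H\,d\mu .$$
The terms in $wq'$ cancel, and we are left with
$$\int\Big[\psi\Big(\mathcal L(w)-\frac{26-c}{12}Sf-q\Big)G+\frac12\psi'qG\Big]d\nu=0 .$$
This is (9). ∎

## 4. A free-field identity

This section is algebraic. Fix $Q\in\mathbb C$ with $c_L=1+6Q^2$. Let $P$ be an indeterminate, and put
$$\Delta_P=\frac{Q^2}4+P^2,\qquad m=Q\lambda-2iP\ell=\sum m_kz^k,\qquad\tilde m=Q\bar\lambda+2iP\bar\ell=\sum\tilde m_kz^k.$$
In formal variables $x_k,y_k$ of weight $k\ge1$, define
$$V(x)=\exp\Big(\sum m_kx_k-\sum b_{jk}x_jx_k\Big),\qquad\tilde V(y)=\exp\Big(\sum\tilde m_ky_k-\sum\bar b_{jk}y_jy_k\Big),$$
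$$\Gamma(x,y)=\exp\Big(2\sum\frac{x_ky_k}k\Big).$$

**Lemma 5.** *We have $W_n^{\Delta_P}V=\mathcal X_nV$ and $\mathcal L_n\tilde V=\mathcal Y_n\tilde V$, where*
$$\mathcal X_n=\frac14\sum_{j+k=n}jk\,\partial_{x_j}\partial_{x_k}-n\Big(\frac{nQ}2+iP\Big)\partial_{x_n}-\sum_{j\ge1}(n+j)\,x_j\partial_{x_{n+j}},$$
$$\mathcal Y_n=\sum_{k\ge1}k\,y_{n+k}\partial_{y_k}-\sum_{j+k=n}y_jy_k+(nQ+2iP)y_n .$$

*Proof.* Write $\mathcal L=\mathcal L(w)$. Subscripts on $B$ denote partial derivatives in its first or second argument.

**Variations.** Put $h=1/f$ and $\beta(z)=B(z,z)=\log(-z^2h'(z))$. By (1),
$$\mathcal Lh(z)=\frac{h'(w)^2}{h(w)}\frac{h(z)}{h(z)-h(w)}-u(z)h'(z)+\frac{h(z)}{w^2}.$$
Let $\tau(z)=h'(w)/(h(w)-h(z))=B_1(w,z)-u(z)$. Then
$$\begin{aligned}
\mathcal LB(z,z')&=-\tau(z)\tau(z')-\big(u(z)\partial_z+u(z')\partial_{z'}\big)\log(h(z)-h(z'))+w^{-2},\\
\mathcal L\ell(z)&=\tfrac{h'}h(w)\,\tau(z)+u(z)\tfrac{h'}h(z)-w^{-2},\\
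\mathcal L\beta(z)&=-\tau(z)^2-u'(z)-u(z)\tfrac{h''}{h'}(z)+w^{-2}.
\end{aligned}$$
Substitute
$$-\tau^2=\partial_w\tau-\tfrac{h''}{h'}(w)\tau,\qquad \tfrac{h'}h=-\tfrac1z-\ell',\qquad \tfrac{h''}{h'}=-\tfrac2z+\beta'.$$
The terms free of $B,\ell,\beta$ cancel, because $\mathcal Lf=0$ at $f=\mathrm{id}$. Using $\lambda=\beta+\ell$, we get
$$\begin{aligned}
\mathcal LB(z,z')&=-B_1(w,z)B_1(w,z')+u(z)\big(B_1(w,z')-B_1(z,z')\big)+u(z')\big(B_1(w,z)-B_1(z',z)\big),\\
\mathcal L\ell(z)&=-\big(\tfrac1w+\ell'(w)\big)B_1(w,z)+u(z)\big(\ell'(w)-\ell'(z)\big),\\
\mathcal L\lambda(z)&=B_{11}(w,z)+\big(\tfrac1w-\lambda'(w)\big)B_1(w,z)+u(z)\big(\lambda'(w)-\lambda'(z)\big).
\end{aligned}\tag{13}$$

**The multiplication term.** Let $\mathsf D=w\partial_w$. We have the elementary identities
$$Sf=6B_{12}(w,w),\qquad w^2q=2\mathsf D\ell+(\mathsf D\ell)^2,\qquad\mathsf D^2\ell=(1+\mathsf D\ell)\mathsf D\lambda,$$
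$$w^2Sf=\mathsf D^2\lambda-\tfrac12(\mathsf D\lambda)^2-\tfrac12w^2q .$$
They give
$$w^2\Big(\frac{c_L}{12}Sf+\Delta_Pq\Big)=\frac12w^2B_{12}(w,w)+\frac Q2\mathsf D^2m-\frac14(\mathsf Dm)^2+iP\,\mathsf Dm.\tag{14}$$

**The first relation.** Let $\langle\cdot\rangle$ replace each power $z^k$ or $z'^k$ by $x_k$. Put $\mathsf A=\log V=\langle m\rangle-\langle B\rangle$ and $\eta=\langle wB_1(w,z)\rangle$. Define
$$\nabla=\sum_kkw^k\partial_{x_k},\qquad\mathcal U=-\sum_{n,j\ge1}w^n(n+j)\,x_j\partial_{x_{n+j}} .$$
Checking on monomials shows that $\langle w^2u(z)(e'(w)-e'(z))\rangle=\mathcal U\langle e\rangle$ for any series $e$ without constant term. So (13) gives
$$w^2\mathcal L\mathsf A=\eta^2+Q\,\mathsf D\eta+(2iP-\mathsf Dm)\eta+\mathcal U\mathsf A .$$
Moreover $\nabla\mathsf A=\mathsf Dm-2\eta$ and $\nabla^2\mathsf A=-2w^2B_{12}(w,w)$. Subtracting (14), we obtain
$$\sum_nw^nW_n^{\Delta_P}V=\Big(\frac14\nabla^2-\frac Q2\sum_kk^2w^k\partial_{x_k}-iP\nabla+\mathcal U\Big)V .$$
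This is the first relation.

**The second relation.** By (1),
$$\mathcal L_n\bar B=(z^{n+1}\partial_z+z'^{\,n+1}\partial_{z'})\bar B+\sum_{j+k=n}z^jz'^k,\qquad\mathcal L_n\tilde m=z^{n+1}\tilde m'+(nQ+2iP)z^n ,$$
where $j,k\geq 1$. This gives $\mathcal L_n\tilde V=\mathcal Y_n\tilde V$. ∎

Let $\mathcal N\subset\mathcal P\otimes\mathbb C(P)$ be the $\mathbb C(P)$-span of all $JG$ and $W_n^{\Delta_P}G$ with $G\in\mathcal P$ and $n\geq1$.

**Proposition 6.**

(a) *Every coefficient of $V(x)\tilde V(y)-\Gamma(x,y)$ lies in $\mathcal N$.*

(b) *Every $G\in\mathcal P$ is congruent modulo $\mathcal N$ to an element of $\mathbb C(P)$.*

*Proof.* (a) Let $\mathsf E$ be a $\mathbb C(P)$-linear functional vanishing on $\mathcal N$. It suffices to show that $\Xi=\mathsf E[V\tilde V]-\mathsf E[1]\Gamma$ is zero.

On $\Gamma$, the operators $k\partial_{x_k}$ and $k\partial_{y_k}$ act as $2y_k$ and $2x_k$. Hence $(\mathcal X_n+\mathcal Y_n)\Gamma=0$. By Lemma 5, $(\mathcal X_n+\mathcal Y_n)\Xi=0$ for all $n$.

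The part of $\Xi$ of $x$-weight $0$ vanishes, since the nonconstant coefficients of $\tilde V$ are eigenvectors of $J$ with nonzero eigenvalue. Suppose that $\Xi\neq0$, and let $N\ge1$ be its lowest $x$-weight. The operator $\mathcal X_n$ lowers $x$-weight by $n$, and $\mathcal Y_n$ preserves it. So the part of $x$-weight $N$ is killed by every $\mathcal X_n$.

In that part, take a nonzero coefficient of a $y$-monomial and clear denominators in $P$. Its leading coefficient in $P$ is a nonzero polynomial in $x$ of weight $N$. Since $\mathcal X_n=-inP\,\partial_{x_n}+(\text{terms free of }P)$, this polynomial is killed by every $\partial_{x_n}$. That is impossible.

(b) The coefficient of $x_{k_1}\cdots x_{k_j}$ in $V$ has weight $\sum k_i$. Its leading term in $P$ is a nonzero multiple of $P^j\ell_{k_1}\cdots\ell_{k_j}$. The monomials in the $\ell_k$ form a basis of $\mathbb C[a_1,a_2,\dots]$. So, weight by weight, the coefficients of $V$ form a basis over $\mathbb C(P)$. The same holds for $\tilde V$ and the variables $\bar a_k$. Now apply (a). ∎

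Proposition 6 consists of countably many linear relations over $\mathbb C(P)$. We call a real value of $P$ *generic* if none of their denominators vanishes there.

From now on $Q^2$ is real, and we choose $Q>0$ or $Q\in i\mathbb R$. For points $z_i\in\mathbb D$ and real numbers $\alpha_i$, put
$$X=\sum_i\alpha_i\big(Q\operatorname{Re}\lambda(z_i)+2P\operatorname{Im}\ell(z_i)\big),\qquad Y=\sum_{i,j}\alpha_i\alpha_j(K+\operatorname{Re}B)(z_i,z_j).$$
The substitution $x_k=\frac t2\sum\alpha_iz_i^k$, $y_k=\frac t2\sum\alpha_i\bar z_i^k$ gives
$$V\tilde V/\Gamma=\exp\big(tX-\tfrac12t^2Y\big).\tag{15}$$
All the series involved converge uniformly on $\mathcal S$. So for generic $P$, the right side of (15) has mean $1$ under any $(c_L,\Delta_P)$-unitarizing measure.

## 5. The obstruction

For integers $j\ge0$, let $r_j=\sqrt{1-e^{-j}}$. Then $K(z,z)=j$ when $|z|=r_j$.

**Proposition 7.** *Suppose that for each large integer $L$ there are a probability measure on $\mathcal S_b$, with expectation $\mathbb E_L$, and a real number $P=P_L$, such that as $L\to\infty$:*

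(i) *$(1+P_L^2)\,\mathbb E_L[\theta]=o(L)$;*

(ii) *$\mathbb E_L[\exp(tX-\frac12t^2Y)]\to1$, uniformly over complex $|t|\le1$, three points with $|z_i|\le r_L$, and $\alpha_1,\alpha_2,\alpha_3\in[-1,1]$.*

*Then $Q^2\ge4$.*

*Proof.* **Case $Q^2\le0$.** Use one point $z$ with $|z|=r_L$, and $\alpha=1$. By (ii) and Cauchy's estimate, $\mathbb E_L[X^2-Y]\to0$ uniformly in $z$. Since $Q\in i\mathbb R$, we have $\operatorname{Re}(X^2)\le4P^2|\ell(z)|^2$.

Now average over $|z|=r_L$. The average of $Y=L+\operatorname{Re}B(z,z)$ is $L$. By (4), the average of $|\ell|^2$ is at most $2\theta$. So $L\le8P^2\,\mathbb E_L[\theta]+o(1)$, which contradicts (i).

**Case $0<Q<2$.** By (3), the smooth kernel $K-\operatorname{Re}B$ is positive semidefinite. Given $f$, let $\mathsf h$ be a continuous centred Gaussian field on $\mathbb D$ with this covariance. Put
$$\varphi=\mathsf h+Q\operatorname{Re}\lambda+2P\operatorname{Im}\ell .$$
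Integrate out $\mathsf h$ and use (ii) with $t=1$. Uniformly in the range of (ii),
$$\mathbb E_L\exp\Big(\sum\alpha_i\varphi(z_i)\Big)=(1+o(1))\exp\Big(\sum\alpha_i\alpha_jK(z_i,z_j)\Big).\tag{16}$$

Let $d\omega$ be normalized arc length on the unit circle. For $0<s<1$, define
$$M_j(\omega)=e^{s\varphi(r_j\omega)-s^2j},\qquad Z(s)=\int M_L(\omega)\,d\omega .$$
By (16), $\mathbb E_LZ(s)\to1$. Put $s_0=Q/2$ and fix $s$ with
$$s_0<s<\min(1,Q).$$
This choice is possible because $0<Q<2$. We show that $Z(s)$ is uniformly integrable and tends to $0$ in probability. That contradicts $\mathbb E_LZ(s)\to1$.

*Uniform integrability.* This is Kahane's moment bound [Ka], arranged so that only (16) is needed. Choose $\delta\in(0,1)$ with $s^2(1+\delta)<1$.

For $j<L$, let $I_j(\omega)=\{\omega':2e^{-j-1}<|\omega-\omega'|\le2e^{-j}\}$. Let $I_L(\omega)=\{\omega':|\omega-\omega'|\le2e^{-L}\}$. Then
$$Z(s)^{1+\delta}\le\sum_{j=0}^L\int M_L(\omega)\Big(\int_{I_j(\omega)}M_L(\omega')\,d\omega'\Big)^\delta d\omega .$$
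To the inner integral, apply the inequality $a^\delta\le b^\delta+ab^{\delta-1}$ with $b=e^{-j}M_j(\omega)$.

For $\omega'\in I_j(\omega)$, the kernel $K$ equals $j+O(1)$ between any two of the three points $r_L\omega$, $r_L\omega'$, $r_j\omega$. So (16) gives
$$\mathbb E_L\big[M_L(\omega)M_j(\omega)^\delta\big]+\mathbb E_L\big[M_L(\omega)M_L(\omega')M_j(\omega)^{\delta-1}\big]\le Ce^{s^2\delta(1+\delta)j}.$$
The set $I_j(\omega)$ has measure $O(e^{-j})$. Hence, uniformly in $L$,
$$\mathbb E_L\big[Z(s)^{1+\delta}\big]\le C\sum_{j\ge0}e^{-\delta(1-s^2(1+\delta))j}<\infty .$$

*Convergence to zero.* For $|z|=r_L$, let $T(z)=L-\operatorname{Re}B(z,z)\ge0$ be the conditional variance of $\mathsf h(z)$. Let $\xi=Q\operatorname{Re}\ell+2P\operatorname{Im}\ell$. On this circle, $\varphi=\mathsf h+Q(L-T)+\xi$. Therefore
$$\mathbb E_L[Z(s)\mid f]=\int\exp\Big(-\big(sQ-\tfrac{s^2}2\big)T+(sQ-s^2)L+s\xi\Big)d\omega .$$
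The function $sQ-s^2/2$ increases on $[0,Q]$, and $sQ-s^2=s_0^2-(s-s_0)^2$. Since $T\ge0$, comparison with the same formula at $s_0$ gives
$$\mathbb E_L[Z(s)\mid f]\le\exp\Big(-(s-s_0)^2L+(s-s_0)\max_{|z|=r_L}|\xi|\Big)\,\mathbb E_L[Z(s_0)\mid f].$$

By (5), $\max|\xi|^2\le2(Q+2|P|)^2\theta L$. So (i) implies that $\max|\xi|/L\to0$ in probability. The last factor has bounded mean. Thus $\mathbb E_L[Z(s)\mid f]\to0$ in probability, and hence $Z(s)\to0$ in probability. ∎

## 6. Proof of Theorem 1

Let $\mu$ be an MKS measure of central charge $c$. Take $\theta_0$ small and let $\nu$ be as in Proposition 4. Put $c_L=26-c$, so that $Q^2=(25-c)/6$. We verify the hypotheses of Proposition 7.

Let $\theta_1=\theta_0/2$. Fix $\psi\in C_c^1([0,\theta_0))$ with $0\le\psi\le1$ and $\psi=1$ on $[0,\theta_1]$. For $P\in\mathbb C$, define the complex measure
$$d\nu_P=\psi(\theta)\,e^{-2(\Delta_P-1)\theta}\,d\nu .$$
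Let $\|\cdot\|$ be the supremum norm on $\{\theta<\theta_0\}$. Below, constants $C$ depend only on $\nu$, $\theta_0$ and $Q$.

**Lemma 8.** *Let $G(P)=\sum_{j=0}^dP^jG_j$, with $G_j\in\mathcal P$, belong to $\mathcal N$. Then for every $p>0$,*
$$\Big|\int G(p)\,d\nu_p\Big|\le C\,2^d\,e^{-2\theta_1p^2}\sum_jp^j\|G_j\| .$$

*Proof.* The function $H(P)=e^{2\theta_1P^2}\int G(P)\,d\nu_P$ is entire. There is a nonzero polynomial $\chi$ such that
$$\chi(P)\,G=JG^{(0)}+\sum_nW_n^{\Delta_P}G^{(n)},$$
where the sum is finite and each $G^{(n)}$ lies in $\mathcal P[P]$. By (10) and rotation invariance,
$$\chi(P)H(P)=-\frac12e^{2\theta_1P^2}\sum_n\int\psi'(\theta)\,e^{-2(\Delta_P-1)\theta}q_nG^{(n)}\,d\nu .$$
On the support of $\psi'$ we have $\theta\ge\theta_1$. So $H$ grows at most polynomially in the sector $|\arg P|\le\pi/4$.

On the two boundary rays $\operatorname{Re}(P^2)=0$, so the definition of $H$ gives $|H(P)|\le C\sum_j|P|^j\|G_j\|$. In the sector, $|P+p|\ge\max(|P|,p)$. By the Phragmén–Lindelöf principle,
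$$\Big|\frac{H(P)}{(P+p)^d}\Big|\le C\sum_jp^{j-d}\|G_j\|$$
throughout the sector. Take $P=p$. ∎

Consider (15), with points and coefficients as in Proposition 7(ii). Write $X=X_0+PX_1$. By (3) and (5),
$$\|X_0\|+\|Y\|\le CL,\qquad\|X_1\|\le C\sqrt L .$$

For $d\ge1$, the coefficient of $t^d$ in (15) is a polynomial in $P$ of degree at most $d$. If we set $x_k=y_k=0$ for $k>N$, it becomes an element of $\mathcal P[P]\cap\mathcal N$, by Proposition 6(a). These truncations converge uniformly as $N\to\infty$. So the bound of Lemma 8 holds for the coefficient itself. Summing over $d$ gives, for $|t|\le1$,
$$\Big|\int\big(e^{tX-t^2Y/2}-1\big)d\nu_p\Big|\le Ce^{-2\theta_1p^2}\exp\big(2\|X_0\|+2p\|X_1\|+2\|Y\|\big)\le Ce^{-2\theta_1p^2+CL+Cp\sqrt L}.\tag{17}$$

Since $\nu(\theta<\epsilon)>0$ for every $\epsilon>0$, there are constants $c_\epsilon>0$ with
$$\nu_p(\mathcal S_b)\ge c_\epsilon\, e^{-2\epsilon p^2}\qquad(p>0).\tag{18}$$

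Take $P_L=p=M\sqrt L$, and let $\mathbb E_L$ be expectation under $\nu_p$, normalized to have mass $1$. By (17), and (18) with $\epsilon=\theta_1/2$, the error in (ii) is at most
$$C\exp\big((-\theta_1M^2+C+CM)L\big).$$
Fix $M$ so large that this tends to $0$. Then (ii) holds.

By (18), the probability that $\theta>2\epsilon$ tends to $0$ for every $\epsilon>0$. Since $\theta<\theta_0$, we get $\mathbb E_L[\theta]\to0$. As $P_L^2=M^2L$, this is (i).

Proposition 7 now gives $Q^2\ge4$, that is, $c\le1$. ∎

## 7. Proof of Theorem 2

**Lemma 9.** *A $(c_L,\Delta)$-unitarizing measure $\pi$ on $\mathcal S_b$ is a $(c_L,\Delta)$-Ward measure below $\infty$.*

*Proof.* Rotation invariance follows from (2) and the Stone–Weierstrass theorem.

For $\frac12<r<1$, put $\theta_r=\log\operatorname{cap}f(r\bar{\mathbb D})$. Then $\theta_r\uparrow\theta$ as $r\uparrow1$. Let $\psi\in C^1_c(\mathbb R)$.

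Fix $r'\in(r,1)$. The function $\theta_r$ is $C^1$ in $f|_{r'\mathbb D}$ for the supremum norm. The vector fields (1) are locally bounded in $\mathbb D$, uniformly over $\mathcal S$. Replace $f$ by its Taylor polynomials, and approximate the resulting functions of finitely many coefficients by polynomials in the $C^1$ norm. This shows that (2) also holds for $\psi(\theta_r)G$:
$$\int\psi(\theta_r)\,W_n^\Delta G\,d\pi=-\int\psi'(\theta_r)\,(\mathcal L_n\theta_r)\,G\,d\pi.\tag{19}$$

By (1), $\mathcal L_nf=v(f)-z^{1-n}f'$. Here $v$ is a Laurent polynomial with $v(\zeta)=q_n\zeta+O(1)$ at infinity. So the real vector field $t\mathcal L_n+\bar t\bar{\mathcal L}_n$ moves the curve $f(r\partial\mathbb D)$ with velocity
$$t\,v(f(z))+zf'(z)\,(\bar tz^n-tz^{-n}).$$
The first term changes $\theta_r$ at the rate $\operatorname{Re}(tq_n)$. The normal component of the second has modulus at most $|t|(r^{-n}-r^n)|zf'(z)|$.

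By Hadamard's formula, the variation of $\theta_r$ is the integral of the normal velocity against a positive kernel. The normal velocity $|zf'(z)|$ produces $r\,\partial_r\theta_r$. Hence
$$|\mathcal L_n\theta_r-\tfrac12q_n|\le C_n(1-r)\,\partial_r\theta_r .$$

Since $\theta_r$ increases in $r$,
$$\int_{1/2}^1\int|\psi'(\theta_r)|\,\partial_r\theta_r\,d\pi\,dr\le\|\psi'\|_{L^1}.$$
So $(1-r)\int|\psi'(\theta_r)|\,\partial_r\theta_r\,d\pi\to0$ along some sequence $r\uparrow1$. Passing to the limit in (19) along this sequence gives (9). ∎

We will use the following consequence of (10). Let $\nu$ be a nonzero $(c_L,\Delta)$-Ward measure below $\infty$. Suppose that $e^{-2(\Delta'-\Delta)\theta}\nu$ is finite for some real $\Delta'$. Then its normalization is $(c_L,\Delta')$-unitarizing. To see this, use the cut-offs $\psi(\theta/N)$ with $\psi(0)=1$, and let $N\to\infty$.

**Existence.** By Proposition 4 and (C), $\pi_\kappa$ is a $(26-c(\kappa),1)$-Ward measure below $\infty$. By (C), the measure $e^{2(1-\Delta)\theta}\pi_\kappa$ is finite exactly when $\Delta>\frac12+\frac\kappa{16}$. In that range $\pi_{\kappa,\Delta}$ is unitarizing.

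**Necessity and uniqueness.** Let $\pi$ be $(c_L,\Delta)$-unitarizing on $\mathcal S_b$. Choose a generic $P$ with $\Delta_P>\max(\Delta,1)$. By Lemma 9, the probability measure $\pi'\propto e^{-2(\Delta_P-\Delta)\theta}\pi$ is $(c_L,\Delta_P)$-unitarizing. It also satisfies $\int\theta\,d\pi'<\infty$.

Under $\pi'$, the right side of (15) has mean exactly $1$. So Proposition 7 applies, with the same measure and the same $P$ for every $L$. It gives $c_L\ge25$.

Write $c_L=26-c(\kappa)$ with $\kappa\in(0,4]$. By Proposition 6(b), the measures $\pi'$ and $\pi_{\kappa,\Delta_P}$ agree on $\mathcal P$. By Stone–Weierstrass they are equal. Removing the weight gives $\pi\propto e^{2(1-\Delta)\theta}\pi_\kappa$. Since $\pi$ is finite, (C) forces $\Delta>\frac12+\frac\kappa{16}$. ∎

## 8. Proof of Theorem 3

Here $c_L=26-c(\kappa)$ and $Q\ge2$. First let $\Delta=\Delta_P$ with $P$ generic. Then $\tilde V(\bar x)=\overline{V(x)}$. For finitely supported $x$, Proposition 6(a) gives
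$$\int|V_f(x)|^2\,d\pi_{\kappa,\Delta}(f)=\exp\Big(2\sum|x_k|^2/k\Big).$$

Let $\mathcal K_N(f)$ be the mean of $|V_f(x_1,\dots,x_N,0,\dots)|^2$ under the Gaussian law with density proportional to $\exp(-2\sum_{k\le N}|x_k|^2/k)$. Since $V_{f_r}(x)=V_f((r^kx_k)_k)$, Fubini's theorem gives
$$\int\mathcal K_N(f_r)\,d\pi_{\kappa,\Delta}=\prod_{k\le N}(1-r^{2k})^{-1}.$$
By subharmonicity, $\mathcal K_N$ increases with $N$. So for these $\Delta$ it suffices to prove that
$$\lim_{N\to\infty}\mathcal K_N(f)=\exp\Big(\frac{c_L}{24}I^L(f)+2\Delta\theta(f)\Big)\tag{20}$$
whenever $f$ is univalent in a disc larger than $\mathbb D$. This is the form of reproducing kernel suggested by the orbit method [KY]. We prove it directly.

**The Gaussian integral.** For such $f$ we have $\|\mathbf B\|<1$, and all coefficients decay geometrically. Gaussian integration gives
$$\lim_N\mathcal K_N=\det(1-\mathbf B\mathbf B^*)^{-1/2}e^{\mathsf M},\qquad\mathsf M=\max_x\Big(2\operatorname{Re}\log V(x)-2\sum\frac{|x_k|^2}k\Big).$$
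By (6), the determinant factor is $e^{I^L/24}$.

The functional is strictly concave. It is maximized at $x=\xi/2$ if
$$m_k-\sum_jb_{jk}\xi_j=\bar\xi_k/k\qquad(k\ge1),\tag{21}$$
and then $\mathsf M=\frac12\operatorname{Re}\sum m_k\xi_k$.

**The maximizer.** Let $\gamma=f(\partial\mathbb D)$. Put $\ell^*=\log(g/z)$ and $\lambda^*=\log(zg'/g)$, with $\ell^*(\infty)=\theta$ and $\lambda^*(\infty)=0$. Put $m^*=Q\lambda^*-2iP\ell^*$.

At points that correspond to the same $\zeta\in\gamma$, both $\operatorname{Re}\ell$ and $\operatorname{Re}\ell^*$ equal $\log|\zeta|$. Both $\operatorname{Im}\lambda$ and $\operatorname{Im}\lambda^*$ equal the angle between the outer normal and the radial direction. Their determinations agree, by continuity along $f_r$ as $r\downarrow0$. Therefore $m^*\circ g^{-1}\circ f-m$ is real on the unit circle.

Write $m^*\circ g^{-1}\circ f=\sum_{k\in\mathbb Z}c_kz^k$, and put $\xi_k=-kc_{-k}$. Reality gives
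$$c_k=m_k-\bar\xi_k/k\qquad(k\ge1).$$
For $w\in\mathbb D$, Cauchy's theorem in the exterior of $\gamma$ gives
$$0=\oint_\gamma m^*(g^{-1}(\zeta))\Big(\frac1{\zeta-f(w)}-\frac1\zeta\Big)d\zeta=\oint_{|z|=1}\sum_kc_kz^k\Big(B_1(z,w)+\frac1{z-w}-\frac1z\Big)dz .$$
Comparing coefficients of $w^k$ gives $c_k=\sum_jb_{jk}\xi_j$. So (21) holds.

**The maximum.** For a pair $(e,e^*)$ of holomorphic functions on $\mathbb D$ and $\mathbb D^*$, let
$$\mathcal E(e)=\frac1\pi\int_{\mathbb D}|e'|^2+\frac1\pi\int_{\mathbb D^*}|(e^*)'|^2 .$$
By Green's formula,
$$\frac1\pi\int_{\mathbb D^*}|(m^*)'|^2=\sum_{k\ge1}k\big(|c_{-k}|^2-|c_k|^2\big)=2\operatorname{Re}\sum m_k\xi_k-\sum k|m_k|^2 .$$
Hence $\mathsf M=\mathcal E(m)/4$.

The pairs $\lambda$ and $\ell$ are orthogonal for the Hermitian form $\mathcal E$. Indeed, let $\vartheta$ be the common boundary value of $\operatorname{Im}\lambda$ and $\operatorname{Im}\lambda^*$ on $\gamma$. By Green's formula, their inner product is a constant multiple of
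$$\oint_\gamma\vartheta\,\partial_n\big(\ell\circ f^{-1}-\ell^*\circ g^{-1}\big)\,ds=\int_0^{2\pi}\big(\operatorname{Im}\lambda^*-\operatorname{Im}\lambda\big)(e^{it})\,dt=0 .$$
Here the two terms $\log\zeta$ cancel, and the last equality is the mean value property.

By (4), $\mathcal E(\ell)=2\theta$. By (6), $\mathcal E(\lambda+\ell)=I^L+4\theta$. So $\mathcal E(\lambda)=I^L+2\theta$, and
$$\mathsf M=\tfrac14\big(Q^2(I^L+2\theta)+8P^2\theta\big)=\tfrac{Q^2}4I^L+2\Delta\theta .$$
Since $\frac1{24}+\frac{Q^2}4=\frac{c_L}{24}$, this proves (20).

**All values of $\Delta$.** For fixed $r$, the functions $I^L(f_r)$ and $\theta(f_r)$ are bounded on $\mathcal S$. Multiply the identity of Theorem 3 by $\int e^{2(1-\Delta)\theta}d\pi_\kappa$. By (C), both sides are then holomorphic in the half-plane $\operatorname{Re}\Delta>\frac12+\frac\kappa{16}$. They agree at uncountably many points, so they agree everywhere. ∎
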